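# Sharp jump of charge order in the two-dimensional Coulomb glass at zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The half-filled lattice Coulomb glass with box-distributed site energies of width $W$ is studied analytically on an $L\times L$ torus. Simulations have been read as showing a first-order transition at $W_c=0.2253$. We prove that charge order is lost in a single sharp jump, at a size-dependent threshold $W_c(L)$ of order $(\ln L)^{-3/4}$. For every $\eta>0$ and $L\to\infty$, the ground state at $W\le(1-\eta)W_c(L)$ is a perfect checkerboard with probability tending to one. At $W\ge(1+\eta)W_c(L)$ its staggered magnetization tends to zero. The proof keeps the unscreened $1/r$ interaction and uses no correlation inequality.

## I. Introduction

In a Coulomb glass (CG), the long-range repulsion of localized electrons competes with random site energies [2]. Without disorder, the half-filled lattice model orders as a checkerboard [3]. In three dimensions, simulations find that this order survives weak disorder, with critical behaviour like that of the random field Ising model (RFIM) [4].

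In two dimensions, Bhandari, Malik and Ahmad [1] annealed samples of up to $96^2$ sites and saw the staggered magnetization drop abruptly with $W$. Extrapolating the position of the drop in $1/L$, they inferred a first-order transition at $W_c=0.2253$ with $\nu=1$ and $\beta=0$. They also fitted the breakup length to $\exp(aW^{-b})$ with $b=1.18$. Later simulations followed this picture [5].

For the planar RFIM, the Imry–Ma argument [6] is marginal, and Binder [7] predicted that wall roughening destroys order, with $b=2$. Aizenman and Wehr [8] proved the absence of order. Ding and Wirth [9] proved $b=4/3$, which is tied to the Leighton–Shor matching theorem [10]. Their upper and lower bounds differ by a constant factor in the exponent, and the upper bound uses ferromagnetic monotonicity. Otto, Palmieri and Wagner [11] obtained sharp energy asymptotics for a linearized model of one wall. Dario, Harel and Peled [12] dispensed with monotonicity, at the price of decay as a power of $\ln\ln L$. They assume a bounded boundary energy, which the Coulomb interaction does not have.

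Bounds that match only up to constants cannot distinguish a jump from a gradual loss of order. We prove that in the CG it is a jump: perfect order and all macroscopic order disappear at asymptotically the same disorder.

Section II defines the model and describes the method. Section III states the theorem, calculates the order of the critical disorder, studies domain walls, and then derives the jump. Section IV concludes.

## II. Model and Method

On the torus $(\mathbb Z/L\mathbb Z)^2$, with $L$ even and $N=L^2$, let
$$H=\sum_x\phi_xS_x+\frac12\sum_{x\ne y}v_L(x-y)S_xS_y,\qquad S_x=\pm\tfrac12,\quad\sum_xS_x=0 .$$
The $\phi_x$ are independent and uniform on $[-W/2,W/2]$. Let $v(x)=1/|x|$ with $v(0)=0$, and let $\hat v$ be its Fourier transform on $\mathbb Z^2$. We take the Ewald kernel $v_L$, whose Fourier coefficients at $k\ne0$ are $\hat v(k)$. (Ref. [1] used the minimum-image convention.) The order parameter is $M_s=N^{-1}\sum_x(-1)^xS_x$ in the ground state, where $(-1)^x=(-1)^{x_1+x_2}$.

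Put $\sigma_x=2(-1)^xS_x$ and $\phi_x=-\frac W2(-1)^xh_x$, so that $h_x$ is uniform on $[-1,1]$. Up to a constant, $4H=\mathcal E(\sigma)-Wh\cdot\sigma$, where
$$\mathcal E(f)=\sum_{x,y}K(x-y)f_xf_y,\qquad \hat K(k)=\tfrac12[\hat v(k+Q)-\hat v(Q)],\qquad Q=(\pi,\pi).$$
The value $\hat K(Q)$ is immaterial for neutral states, and we set it to $L$. The two checkerboards are $\sigma\equiv\pm1$.

Write $\bar f$ for the spatial mean, and set
$$Tf(x)=f(x-e_1),\qquad Af=\tfrac12(f+Tf),\qquad d_if(x)=\tfrac12[f(x)-f(x-e_i)].$$
We view $df=(d_1f,d_2f)$ as a function on bonds, and call a bond broken if $d\sigma\neq0$ on it. Constants $c,C>0$ are universal.

**The kernel.** With $\vartheta_a(k)=\sum_ne^{-a^2n^2+ikn}$,
$$\hat v(k)=\frac2{\sqrt\pi}\int_0^\infty[\vartheta_a(k_1)\vartheta_a(k_2)-1]\,da .\tag{1}$$
Poisson summation shows that $\hat v$ is smooth apart from a term $2\pi/|k|$ at the origin. It also shows that $v_L-v$ is $O(L^{-1})$, with gradient $O(L^{-2})$, on the fundamental square.

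By Jacobi's product formula, $\vartheta_a$ is positive and has positive derivative in $\cos k$. Therefore $\hat K=\sum_ia_i\sin^2(k_i/2)$ with $a_i\ge c$, where the first term is $\hat K(k_1,0)$. The $a_i$ are smooth away from $Q$. Hence
$$\mathcal E(f)\ge c\|df\|_2^2,\qquad \mathcal E(f)=\mathcal E(d_1f)+\mathcal E(Af),\qquad\mathcal E(Af)=\mathcal S(df),\tag{2}$$
where the form $\mathcal S$ has symbol $a_i\cos^2(k_1/2)$ in component $i$. The kernel of $\mathcal S$ is $O(|x|^{-3})$, and that of the bilinear form $\mathcal E(f,Ag)$ is $O(|x|^{-2})$.

**Probabilistic inputs.** We use two known estimates.

(P1) If $F(h)$ is convex or concave and 1-Lipschitz, then $\mathbb P(|F-\mathbb EF|>u)\le Ce^{-cu^2}$ [13].

(P2) Let $g_x$ be independent symmetric variables on an $n\times n$ box, with $\mathbb P(|g_x|>u)\le2e^{-cu^2}$. With probability at least $1-Ce^{-u^2}$, every $f$ supported in the box satisfies
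$$|g\cdot f|\le C[(\ln 2n)^{3/4}+u]\,\|df\|_1 .$$
For Gaussians and indicator functions this is in [9, Sec. 2.4], following [10]. Level sets give general $f$, and the contraction principle [14, Lemma 4.6] gives general laws. The bound also holds for $f-\bar f$ on a torus, since cutting the torus open increases the variation of $f-\bar f$ by a bounded factor.

**Method.** We glue two oppositely ordered states along a rough droplet. The energy gained from the disorder must not exceed the cost of the wall, and this bounds the order parameter. Just above the threshold, we find a scale at which disorder has reduced the wall tension almost to zero while walls are still dilute. Gluing with these cheap walls forces the order parameter to vanish.

## III. Results and Discussions

Define
$$Z=\max_{\sigma\ \text{nonconstant}}\frac{h\cdot(\sigma-\bar\sigma)}{\mathcal E(\sigma)},\qquad W_c(L)=\frac1{\mathbb EZ},$$
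where the maximum includes non-neutral $\sigma$.

**Theorem.** *Fix $0<\eta<1$.*

*(a) $c(\ln L)^{-3/4}\le W_c(L)\le C(\ln L)^{-3/4}$.*

*(b) If $W\le(1-\eta)W_c(L)$, the ground state is a perfect checkerboard with probability at least $1-C\exp[-c\eta^2(\ln L)^{3/2}]$.*

*(c) As $L\to\infty$, $\mathbb E|M_s|\to0$ uniformly for $(1+\eta)W_c(L)\le W\le\ln L$.*

### A. Calculation of the critical disorder

Let $R$ be a length to be chosen, and put $t=W/R$. Let $F_{\pm t}(h)$ be the minimum of $\mathcal E(\sigma)-Wh\cdot\sigma\mp t\sum\sigma_x$ over all $\sigma$, neutral or not. Call the almost surely unique minimizers $\sigma^\pm$, and set
$$m=\mathbb E\sigma_0^+\ge0,\qquad\Delta=\sigma^--\sigma^+,\qquad\varrho=\mathbb E\,\mathcal E(\sigma^+)/N .$$
The triple $(h,\sigma^+,\sigma^-)$ is stationary and has the law of $(-h,-\sigma^-,-\sigma^+)$. In particular $\mathbb E[h_x\Delta_x]=0$. Comparison with $\sigma\equiv1$ gives
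$$\mathcal E(\sigma^+)\le Wh\cdot(\sigma^+-1)\le2WN.\tag{3}$$

**Lemma 1.** $2\,\mathbb E|M_s|\le m+C(1+W)^2R/(WL)$.

*Proof.* Suppose the minimizer for $F_0$ has charge $q=\sum(-1)^x\sigma_x>0$; the other sign is symmetric. Flip $q/2$ positive charges chosen uniformly at random. Each Fourier mode other than $Q$ is multiplied, in the mean, by a factor in $[0,1]$, and acquires variance at most $2q$. So the expected energy rises by at most $(C+W)q-q^2/L\le C(1+W)^2L$.

The neutral ground state therefore has energy at most $F_0+C(1+W)^2L$. Using it as a competitor for $F_{\pm t}$ gives
$$2tN|M_s|\le F_0-\min(F_t,F_{-t})+C(1+W)^2L .$$
Now $\mathbb E(F_0-F_t)\le tNm$, and $\mathbb E|F_t-F_{-t}|\le CWL$ by (P1). ∎

**A rough droplet.** The construction adapts the multiscale polygon of Ding and Wirth [9], but its shape is drawn independently of $h$.

Let $n$ be large, $\alpha=n^{-1/2}$ and $g_0=0$ on $[0,1]$. For $0\le k<n$, give each 16-adic interval $I$ of length $16^{-k}$ an independent fair sign $\xi_I$, and put
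$$g_{k+1}(x)=g_k(x)+\alpha\,\xi_I\operatorname{dist}(x,\partial I),\qquad x\in I .$$
The region $D_1=\{0<x<1,\ -1<y<g_n(x)\}$ has expected perimeter at most 5. Attach to each $I$ the *probe*
$$\Pi_I=\{(x,y):\ x\text{ in the middle half of }I,\ |y-g_k(x)|\le\alpha|I|/16\}.$$

This probe is at vertical distance at least $3\alpha|I|/16$ from the graph of $g_{k+1}$. All later graphs and probes are within $\alpha|I|/16$ of that graph. Thus the probes are disjoint, and $\Pi_I$ lies inside $D_1$ if $\xi_I=1$ and outside otherwise. Its distance from $\partial D_1$ is at least $c|I|/n$. The square roots of the probe areas sum to $n^{3/4}/4$.

Take $R=32^n\ell\le cL$ with $\ell\ge1$. Obtain $D$ from $D_1$ by a dilation by $sR$, a uniform rotation and a uniform translation on the continuum torus. Here $s=s_1s_2$ has independent factors, with $\log_2s_1$ uniform on $[-1,0]$ and $\mathbb P(s_2>u)=(1-u)^2$ on $[0,1]$. Let $\chi_0$ be the indicator of $D$ on the lattice.

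**Lemma 2.** *Let $\chi$ be a random $\{0,1\}$-valued field, possibly depending on $h$, that equals $\chi_0$ at distance more than $10\ell$ from $\partial D$. Put $\sigma=\sigma^++\chi\Delta$. Then*
$$c\,m^3Wn^{3/4}R\le\mathbb E\Big[s^{-1}\Big(\mathcal E(\sigma)-\mathcal E(\sigma^+)-Wh\cdot(\chi-\chi_0)\Delta+2t\sum_x\chi_x\Big)\Big].\tag{4}$$

*Proof.* Assume $m>0$, and condition on $s$, the rotation and the translation. The expectation of the round bracket is at least the expected energy of $\sigma$ in the field $t$, minus $\mathbb EF_t(h)$. So it is nonnegative, which is all we need for $s<1/4$.

For $s\ge1/4$ we tilt the disorder in the probes. Let $N_I$ be the number of sites in the image of $\Pi_I$, and put
$$\kappa=\frac m4,\qquad\psi(y)=\min\Big(1,\frac{1-|y|}{\kappa}\Big),\qquad\theta_I=-\frac{\xi_Im^2}{16\sqrt{N_I}} .$$
Define $h'$ by $h'_x=h_x+\theta_I\psi(h'_x)$ in each probe, and $h'=h$ elsewhere. Relative to the uniform law, $h'_x$ has density $1-\theta_I\psi'$. Also $\psi(h'_x)=1$ with probability $1-\kappa$.

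On a probe, $\sigma=\sigma^+$ if $\theta_I>0$ and $\sigma=\sigma^-$ if $\theta_I<0$. Given the signs, each of its sites therefore has $\mathbb E[(h'_x-h_x)\sigma_x]\ge|\theta_I|(m-\kappa)$. So the tilt lowers the expected energy of $\sigma$ by at least $\frac3{64}m^3W\,\mathbb E\sum_I\sqrt{N_I}$.

It lowers the expected minimum by less. Given the coarser signs, average over the sign $\xi_I$ of a finest probe. The resulting density $\rho_I$ on that probe satisfies
$$\|\rho_I-1\|_2^2\le\cosh(N_I\theta_I^2/\kappa)-1\le(m^3/64)^2,$$
because $\psi'$ has mean zero and mean square $1/\kappa$. By the Efron–Stein inequality, $F_t$ has variance at most $W^2N_I$ in these variables. By Cauchy–Schwarz, replacing $\rho_I$ by 1 changes $\mathbb EF_t$ by at most $\frac1{64}m^3W\sqrt{N_I}$. Removing the tilts in this way, from the finest level to the coarsest, gives
$$\mathbb EF_t(h')\ge\mathbb EF_t(h)-\tfrac1{64}m^3W\,\mathbb E\sum_I\sqrt{N_I}.$$

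Since $\sigma$ is a competitor for $F_t(h')$, the round bracket has expectation at least $\frac1{32}m^3W\,\mathbb E\sum_I\sqrt{N_I}\ge c\,m^3WsRn^{3/4}$. Divide by $s$ and average. ∎

The law of $s$ was chosen so that the Coulomb energy of the cut has a favourable sign. Averaging over cuts for this purpose goes back to the electrostatic inequalities of [15].

**Lemma 3.** *Let $g^\pm$ be either $\sigma^\pm$ or $d_1\sigma^\pm$, and let $g=g^--g^+$. Then*
$$\mathbb E\big[s^{-1}\big(\mathcal E(g^++\chi_0g)-\mathcal E(g^+)\big)\big]\le CR\,\mathbb Eg(0)^2+C\frac{R^3}{L}\Big(\mathbb Eg(0)^2+\frac{\mathbb E\,\mathcal E(g)}N\Big).$$

*Proof.* Put $\Gamma(x)=\mathbb E[s^{-1}|D\cap(D+x)|]$ and $p=\Gamma(0)-\Gamma$. The fields $g^\pm$ are stationary, independent of $D$, and have equal mean energies. Expanding the square shows that the left side equals
$$-\sum_xK(x)\,p(x)\,\mathbb E[g(0)g(x)].\tag{5}$$
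This identity holds for any even kernel in place of $K$.

We have $p(x)=|x|f(x)$, where
$$f(x)=R\,\mathbb Ef_0\Big(\frac{|x|}{sR}\Big),\qquad f_0(u)=u^{-1}\,\mathbb E|D_1\setminus(D_1+ue)|,$$
and $e$ is a uniform unit vector. The function $f_0$ is bounded and tends to zero. It satisfies $f_0(2u)\le f_0(u)$ by the triangle inequality. So its average over $s_1$, namely $(\ln2)^{-1}\int_u^{2u}f_0(y)\,dy/y$, is nonincreasing.

Averaging next over $s_2$ makes $f$ a positive mixture of the functions $(1-|x|/a)_+^2$. These are positive definite on $\mathbb R^2$ by Askey's theorem [16]. Thus $f$ is positive definite, with $f(0)\le CR$.

On the torus,
$$2\widehat{Kp}(k+Q)=\big[\Gamma(0)\hat v_L(k)-\widehat{v\Gamma}(k)\big]-\widehat{(v_L-v)\Gamma}(k).$$
For $k\ne0$, the bracket is the transform of $f\,1_{x\ne0}$ on $\mathbb Z^2$, so it is at least $-f(0)$. For $k=0$ it is nonnegative, since $\hat v_L(0)\ge L$ and $R\le cL$.

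The last term is at most $CR^4/L$ in absolute value, and at most $CR^3/(L|k|)$ after one summation by parts. Hence $\widehat{Kp}\ge-CR-C(R^3/L)(1+\hat K)$. Insert this in (5), using that the covariance of $g$ has nonnegative transform. ∎

Now take $\ell=1$, $\chi=\chi_0$, and $n$ maximal subject to $R^3\le L$. By (3) and Lemma 3, the right side of (4) is at most $C(1+W)R$. With Lemma 1 this gives the preliminary bound
$$\mathbb E|M_s|\le C\big[(1+W^{-1})(\ln L)^{-3/4}\big]^{1/3},\qquad W\le\ln L.\tag{6}$$

*Proof of (a) and (b).* Every $\sigma$ satisfies $h\cdot\sigma\le Z\mathcal E(\sigma)+|\sum h_x|$. So if $WZ<1$, the ground state is a checkerboard.

By (2) and (P2), $\mathbb EZ\le C(\ln L)^{3/4}$. At $W=C'(\ln L)^{-3/4}$ with $C'$ large, (6) forces $\mathbb P(WZ<1)\le1/2$. Since $Z\ge0$, this gives $\mathbb EZ\ge c(\ln L)^{3/4}$ and proves (a).

The isoperimetric inequality gives $\|\sigma-\bar\sigma\|_2\le C\mathcal E(\sigma)$. So $Z$ is convex and $C$-Lipschitz, and (P1) proves (b). ∎

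### B. Properties of the domain wall

Walls can carry charge. Shifting a piece of wall by one lattice spacing reverses its charges, and random shifts will make the wall energy effectively short-ranged. We first prepare the form that results.

Fix a small $\epsilon>0$. Constants $C_\epsilon$ may depend on $\epsilon$ and on parameters fixed before it. Let $K_\mu$ be the infinite-lattice kernel $K$ multiplied by $e^{-\mu|x|}$. For a function $j=(j_1,j_2)$ on bonds, put
$$\mathcal R_1(j)=\mathcal E(Aj_1)+\mathcal S(Aj)+\sum_{x,y}K_\mu(x-y)j_1(x)j_1(y).$$
Let $\mathcal R$ be the average of $\mathcal R_1$ and its image under exchange of the axes.

**Lemma 4.** *There are $\mu>0$, a range $\rho$, and a form $\mathcal Q(j)=\sum_bq_b(j)$ invariant under the lattice symmetries, with the following properties. Each $q_b(j)\ge c\,j_b^2$ is a quadratic form in the values of $j$ within distance $\rho$ of the bond $b$. For large $L$,*
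$$\mathcal R(j)+\epsilon\|j\|_2^2\le\mathcal Q(j),\qquad\mathcal Q(d\sigma)\le(1+C\epsilon)\,\mathcal E(\sigma).$$

*Proof.* The function $(1-e^{-\mu|x|})/|x|=\int_0^\mu e^{-u|x|}du$ is positive definite and equals $\mu$ at the origin. So $\hat K_\mu\le\hat K+\mu/2$. By (2), $\mathcal R(d\sigma)\le\mathcal E(\sigma)+\mu\|d\sigma\|_2^2$.

The symbols of $\mathcal R_1$ are continuous, and that of $j_2$ is nonnegative. The Yukawa kernel obeys (1) with the extra weight $e^{-\mu^2/4a^2}$. Hence $\hat K_\mu(k)\ge\hat K_\mu(0)+c|k|^2$, and $\hat K_\mu(0)\to0$ as $\mu\to0$. Near $k=0$ the term $\mathcal S$ contributes at least $c$. So for small $\mu\le\epsilon$ the symbol of $j_1$ is bounded below, and both symbols of $\mathcal R$ exceed a universal $c_0>0$.

Approximate the square root of (symbol $+\frac32\epsilon-\frac12c_0$) uniformly by a cosine polynomial, with coefficients $\beta_0$. Then $q_b=\frac12c_0j_b^2+(\beta_0*j)_b^2$ gives $\epsilon\|j\|_2^2\le\mathcal Q-\mathcal R\le2\epsilon\|j\|_2^2$. The convolution runs over bonds parallel to $b$. ∎

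We write $\mathcal Q(\sigma)$ for $\mathcal Q(d\sigma)$, and $\mathcal Q_U$ for the sum over bonds in $U$. Lattice functions are extended as constants on unit squares.

For $z\in\mathbb Z^2$, the flat wall $\sigma^z$ is $+1$ to the left of the line $\mathbb Rz$ and $-1$ elsewhere. A configuration is *admissible* in a region if it equals the flat wall outside the region and within $2\rho$ of its boundary. Let $\Diamond_z$ be the square with diagonal $[0,z]$.

For a path $\gamma$, let $w_\gamma$ be the winding number of $\gamma$ closed by its chord. For a norm $\tau$, let $\tau(\gamma)$ be the $\tau$-length of $\gamma$.

The next lemma is a uniform version of the homogenization of frustrated lattice energies [17]. Part (a) uses the blow-up method of [18].

**Lemma 5.** *There is a norm $\tau\ge c|\cdot|$, invariant under quarter turns, with the following properties.*

*(a) Every $\sigma$ has a mollification $u$, of range at most $C_\epsilon$, with*
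$$\tfrac12\int\tau(\nabla u)\le(1+C\epsilon)\mathcal Q(\sigma),\qquad\|u-\sigma\|_1\le C_\epsilon\mathcal Q(\sigma).$$

*(b) Let $\gamma$ be a simple polygonal path from $0$ to $V\in\mathbb Z^2$ in $\Diamond_V$. Suppose it follows the diagonal wherever it is within $C_\epsilon$ of the boundary. Then some admissible $\sigma$ has*
$$\mathcal Q_{\Diamond_V}(\sigma)\le(1+C\epsilon)\tau(\gamma)+C_\epsilon,\qquad\|\sigma-\sigma^V-2w_\gamma\|_1\le C_\epsilon\tau(\gamma).$$

*Proof.* For $|z|\ge10\rho$, let $\tau_0(z)$ be the least admissible energy in the closed square with midline $[0,z]$. A wall must cross this square, so $\tau_0(z)\ge c|z|$. Let $\tau$ be the largest norm not exceeding $\tau_0$.

(a) Take a smooth radial probability density $\zeta$ on the unit disc, and mollify at scale $a$. Let $U$ be the disc of radius 2. It suffices to show, for large $a$ and all $\sigma$ and $y$, that
$$\tfrac12\tau(\nabla u(y))\le a^{-2}\sum_b(\zeta+\epsilon1_U)\big((b-y)/a\big)\,q_b ,$$
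and then to integrate over $y$. The $L^1$ bound follows from $q_b\ge c\,j_b^2$.

Suppose the inequality fails along a sequence $a\to\infty$. Rescale about $y$ to obtain functions $\sigma_a$ and energy measures $\nu_a=a^{-1}\sum_bq_b\delta_{(b-y)/a}$. They satisfy
$$\tfrac12\tau\big(\nabla(\zeta*\sigma_a)(0)\big)>\nu_a(\zeta)+\epsilon\,\nu_a(U).\tag{7}$$
By the relative isoperimetric inequality, the left side is at most $C_\epsilon\min(1,\nu_a(U)^2)$. So $\nu_a(U)$ is bounded away from $0$ and $\infty$. Along a subsequence, $\nu_a\to\nu$ weakly, and $\sigma_a$ converges in $L^1$ to a $\pm1$-valued function of bounded variation.

At a point of the reduced boundary of the limit, take a small square aligned with the tangent. For large $a$ it corresponds to a lattice square with some midline $z$. There $\sigma$ differs from the flat wall at $o(|z|^2)$ sites, where $o$ refers to shrinking the square.

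Among the concentric squares smaller by a fraction between $\theta$ and $2\theta$, one has only $o(|z|)/\theta$ such sites within $2\rho$ of its boundary. Making $\sigma$ flat outside it gives a competitor for $\tau_0(z)$, at extra cost $C_\epsilon(\theta+o(1)/\theta)|z|$. Since $\theta$ is arbitrary, $\nu$ dominates $\tau$-length on the reduced boundary. By convexity of $\tau$, the limit of the left side of (7) is at most $\nu(\zeta)$. This is a contradiction.

(b) Choose finitely many $z_i$ such that every vector $y$ can be written as $\sum\alpha_iz_i$ with $\sum|\alpha_i|\tau_0(z_i)\le(1+\epsilon)\tau(y)$. Form the planar graph made of the lines in directions $z_i$ through the points of $a\mathbb Z^2$, with $a$ a large integer. Give these lines the weight $\tau_0(z_i)/|z_i|$ per unit length.

Cut $\gamma$ into pieces of a fixed length much larger than $a$, and replace each piece by a path in the graph. The new path has weight at most $(1+2\epsilon)\tau(\gamma)+C_\epsilon$. It stays within $C_\epsilon$ of $\gamma$, and the replacement sweeps an area at most $C_\epsilon\tau(\gamma)$.

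Keep the edges traversed an odd number of times. Along each, place repeated copies of the minimizer for $\tau_0(z_i)$, stopping at a fixed distance from the vertices. Each edge has weight at least proportional to $a$, while the cost near a vertex is independent of $a$. So for large $a$ the vertices add at most a fraction $\epsilon$. Restoring the flat wall near the two ends costs $C_\epsilon$. ∎

We now enter the regime
$$(1+\eta)W_c(L)\le W\le\Theta(\ln L)^{-3/4},\tag{8}$$
with $\Theta$ fixed. Here $W\sqrt{\ln L}\to0$. Fix $\delta\le c\eta$ and put
$$B=c_1(\delta/W)^{4/3},\qquad J=\big\lceil\Theta^{4/3}/(c_1\delta^{4/3})\big\rceil,\qquad\lambda=\delta\,2^{-J-1},\qquad\epsilon=\delta\lambda,$$
where $c_1$ is a small universal constant. Note that $JB\ge\ln L$. From here on, $o(1)$ refers to $L\to\infty$, uniformly in (8).

**Lemma 6.** *For large $L$ there are a deterministic scale $r$, a lattice vector $V$ with $1\ll|V|\le r\lceil\ln L\rceil$, and an event $\Omega$ of probability at least $1-L^{-3}$, with the following properties. Put $\Lambda=r\exp[c(\lambda/W)^{4/3}]$.*

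*(a) $\ln(L/r)\ge c(\eta/W)^{4/3}$.*

*(b) On $\Omega$, if $\sigma$ equals a constant $\sigma_\infty$ outside a square of side $\Lambda/2$, then*
$$W|h\cdot(\sigma-\sigma_\infty)|\le(1-\lambda/4)\,\mathcal Q(\sigma).\tag{9}$$

*(c) $\varrho\le C_\epsilon/\Lambda$, whatever the value of $t\ge0$.*

*(d) On $\Omega$, the admissible minimum of $\mathcal Q_{\Diamond_V}(\sigma)-Wh\cdot(\sigma-\sigma^V)$ is at most $C\delta|V|$. A minimizer has at most $C_\epsilon a$ broken bonds in any square of side $a\ge1$. The same holds after lattice translations and quarter turns of the diamond.*

*Proof.* Write $h(\gamma)=2\int hw_\gamma$, and call $\tau(\gamma)-Wh(\gamma)$ the *net energy* of $\gamma$. For lattice points $x,y$ and integer $r\le L/10$, let $X_r(x,y)$ be the infimum of the net energy over polygonal paths from $x$ to $y$ with diameter at most $r$ and $\tau(\gamma)\le r/\lambda$. If there is no such path, set $X_r=\infty$.

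*Step 1: the event $\Omega$.* Since $\|w_\gamma\|_2\le C\tau(\gamma)$, the function $X_r(x,y)$ is concave and $CWr/\lambda$-Lipschitz in $h$. By (P1) and a union bound, we may require on $\Omega$ that
$$|X_r-\mathbb EX_r|=o(r)\ \text{ for all }r,x,y,\qquad WZ\ge1+\eta-o(1),\qquad\Big|\sum h_x\Big|\le CL\sqrt{\ln L}.$$

We also require a polygon bound. Put $\beta(u)=(\ln2u)^{3/4}+\sqrt{\ln L}$. Let $w$ be the winding number of a closed chain of $k$ segments of length at most $r$, with total diameter at most $r'$, where $r\le r'\le L/10$. Then
$$\Big|\int hw\Big|\le Ckr\,\beta(r'/r).\tag{10}$$
If $w$ is any integer-valued function on the torus whose jumps form such a chain, of any diameter, the same bound holds for $w-\bar w$ with $r'=L$.

To prove this, round the vertices to lattice points, at cost $O(kr)$. Then replace each segment by a path in a grid whose spacings lie in $[r,2r]$. Each replacement changes $w$ by one of at most $L^C$ fixed functions of $L^2$ norm $O(r)$. Hoeffding's inequality bounds its contribution by $Cr\sqrt{\ln L}$. What remains is constant on grid blocks and has variation $O(k)$ on the block lattice. Apply (P2) to the block sums of $h$ divided by $r$, with a union bound over positions and scales.

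*Step 2: passing between scales.* Say that $r$ has *margin* $\lambda'$ if, on $\Omega$, every path of diameter at most $r$ has net energy at least $\lambda'\tau(\gamma)$. For such paths $|h(\gamma)|\le Cr\tau(\gamma)$, so $r_0=\lfloor c/W\rfloor$ has margin $1/2$.

Cut a path of diameter at most $r'$ at its successive exits from discs of radius $r/3$, each centred at the previous cut. This gives $k\le C\tau(\gamma)/r$ complete arcs and one remainder. If $k=0$, the path has diameter at most $r$. Otherwise its net energy is the sum of those of the pieces, plus a polygon term bounded by $CWkr\beta(r'/r)$ through (10). We draw three conclusions.

(i) If $r$ has margin $\lambda'$, then $r'$ has margin $\lambda'-CW\beta(r'/r)$.

(ii) If $r\le L/10$ has nonnegative margin, then $\ln(L/r)\ge c(\eta/W)^{4/3}$.

Indeed, apply the cutting to the level lines of the function $u$ of Lemma 5(a), and use the torus form of (10). Subtracting the means of the winding numbers of the arcs costs at most $C\sqrt{\ln L}$ per unit length. The coarea formula and Lemmas 4 and 5(a) then give
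$$WZ\le(1+C\epsilon)\big(1+CW\beta(L/r)\big)+C_\epsilon W .$$
Compare this with $WZ\ge1+\eta-o(1)$.

(iii) Suppose that $r\ge r_0$ has margin $\lambda'\ge\lambda$, and that
$$\mathbb EX_r(0,z)\ge\delta r\quad\text{for all }z\in\mathbb Z^2\text{ with }r/4\le|z|\le r.\tag{11}$$
Then $\lceil re^B\rceil$ has margin $\lambda'/2$.

Indeed, every complete arc has net energy at least $\delta r/2$. If its $\tau$-length exceeds $r/2\lambda$, this follows from the margin. Otherwise it follows from (11) and Step 1, after extending the arc to the nearest lattice points and approximating it by polygons. For small $c_1$, the polygon term is at most $k\delta r/4$. This is at most half the total net energy of the pieces, which proves (iii).

Starting from $r_0$, apply (iii) for as long as (11) holds. By (ii) and $\delta\le c\eta$, the scales stay below $L/10$. Since $JB\ge\ln L$, the iteration stops in fewer than $J$ steps. At the final scale $r$, the margin is at least $\lambda$, and some $z$ with $r/4\le|z|\le r$ has $\mathbb EX_r(0,z)<\delta r$. Part (a) is now (ii).

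*Step 3: walls are dilute.* By (i), the scale $\Lambda$ has margin $\lambda/2$. Applying this to level lines, with Lemma 5(a), gives (9).

Divide the torus into rectangles with sides between $\Lambda/8$ and $\Lambda/2$. Apply (9) to $\sigma^+$ restricted to each rectangle and extended by $+1$. With (3) and Lemma 4, this gives on $\Omega$
$$\mathcal E(\sigma^+)\le(1-\lambda/4)\big[(1+C\epsilon)\mathcal E(\sigma^+)+C_\epsilon N/\Lambda\big].$$
Since $C\epsilon\le\lambda/8$, we get $\mathcal E(\sigma^+)\le C_\epsilon N/\Lambda$. Off $\Omega$, use (3). This proves (c).

*Step 4: walls are cheap.* Put $M=\lceil\ln L\rceil$ and $V=Mz$. On $\Omega$, every pair $(x,x+z)$ is joined by a path of net energy at most $2\delta r$ from the class defining $X_r$. By symmetry the same is true for the rotations of $z$.

Concatenate $M$ such paths from $0$ to $V$, replacing the first and last ten by straight segments. Erase the loops. This does not increase the net energy, because $\Lambda\gg|V|$ has positive margin. The resulting simple path has net energy at most $8\delta|V|+o(|V|)$, and $\tau$-length at most $5|V|/\lambda$. By Lemma 5(b), the admissible minimum is at most
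$$8\delta|V|+C\epsilon|V|/\lambda+o(|V|)\le C\delta|V|.$$

Finally, let $\sigma$ be a minimizer and $U$ a square of side $a\le C|V|$; larger squares follow from these. Replacing $\sigma$ by $\sigma^V$ in $U$ shows that
$$\mathcal Q_U(\sigma)-Wh\cdot(\sigma-\sigma^V)1_U\le C_\epsilon a .$$
Apply (9) to $\sigma$ and to $\sigma^V$, each restricted to $U$ and extended by $-1$. This gives $\frac\lambda4\mathcal Q_U(\sigma)\le C_\epsilon a$, which completes (d). ∎

### C. Distribution of staggered magnetization

*Proof of (c).* We work first in the regime (8). In the droplet construction take $\ell=|V|$ and $n=\lfloor c(\eta/W)^{4/3}\rfloor$, with $c$ so small that $32^{3n}\le L/r$. By Lemma 6,
$$\varrho\,\ell\ln L\to0,\qquad\varrho R^2/L\to0,\qquad R/(WL)\to0,\qquad Wn^{3/4}\ge c\eta.\tag{12}$$
We construct $\chi$ so that the right side of (4) is at most $C\delta R+o(R)$.

If $sR\ge\ell$, let $\mathcal N$ be the set of sites within $10\ell$ of $\partial D$. Otherwise, let it be the set of sites within distance 3 of a broken bond of $\chi_0$. This set is independent of $h$, and $\mathbb E[s^{-1}|\mathcal N|]\le C\ell R$. By (2), $\mathbb E|d\sigma^\pm|\le C\varrho$ on each bond. So the number $n_\Delta$ of bonds meeting $\mathcal N$ across which $\Delta$ changes satisfies
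$$\mathbb E[s^{-1}n_\Delta]\le C\varrho\ell R=o(R).$$

*Step 1: inserting cheap walls.* If $sR<\ell$, put $\chi'=\chi_0$.

Otherwise, tile the plane by the squares spanned by $V$ and its quarter turn. Let $\chi^\#$ be the indicator of the tiles whose centres lie in $D$. Its boundary consists of at most $C\operatorname{Per}(D)/\ell$ tile edges $e$. The diamonds with these edges as diagonals have disjoint interiors. How the sites lying on an edge are assigned changes the bound in Lemma 6(d) only by $o(\ell)$.

Let $n_e$ count the bonds within $3\ell$ of $e$ across which $\Delta$ changes. Enclose each contour of $\Delta$ there in a square, and merge squares that touch. Outside squares of total side at most $Cn_e$, the field $\Delta$ then takes a single value $\Delta_e\in\{0,\pm2\}$ on the diamond. (If $n_e\ge c\ell$, one square suffices.)

If $\Delta_e=0$, or if $\Omega$ fails, put $\chi'=\chi^\#$ in the diamond. Otherwise choose $\chi'$ there so that $\frac12\Delta_e(2\chi'-1)$ is the minimizer of Lemma 6(d), with flat wall $\frac12\Delta_e(2\chi^\#-1)$. Outside the diamonds put $\chi'=\chi^\#$. On $\Omega$, each diamond then has
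$$\mathcal Q_\Diamond(\Delta_e\,d\chi')-Wh\cdot\Delta_e(\chi'-\chi^\#)1_\Diamond\le C\delta\ell+C_\epsilon .$$

Replacing $\Delta_e$ by $\Delta$ changes this by at most $C_\epsilon n_e$. For the first term, this is because the enclosing squares contain at most $C_\epsilon n_e$ broken bonds of $\chi'$ and $\chi^\#$, by Lemma 6(d). For the second, the function $(\Delta-\Delta_e)(\chi'-\chi^\#)1_\Diamond$ has variation at most $C_\epsilon n_e$, and (9) applies to its level sets.

Lastly, reset $\chi'$ to $\chi_0$ at both ends of every bond across which $\Delta$ changes. This costs at most $C_\epsilon n_\Delta$.

The term $h\cdot\Delta(\chi^\#-\chi_0)$ has mean zero, because $\chi^\#-\chi_0$ is independent of $h$. The events $sR<\ell$ and $\Omega^c$ have vanishing probability, and each contributes $o(R)$. With $j=\Delta\,d\chi'$, we have shown
$$\mathbb E\big[s^{-1}\big(\mathcal Q(j)-Wh\cdot(\chi'-\chi_0)\Delta\big)\big]\le C\delta R+o(R),\qquad\mathbb E[s^{-1}\|d\chi'\|_1]\le C_\epsilon R.\tag{13}$$

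*Step 2: neutralizing the wall.* Lift a neighbourhood of $D$ to the plane. Give independent fair signs $\omega$ to the cells of an isotropic Poisson line tessellation, with intensity such that $\mathbb E\,\omega_x\omega_y=e^{-\mu|x-y|}$. Put
$$\chi=A\chi'+\omega\,d_1\chi'.$$
Thus $\chi$ equals $\chi'$ in some cells and its unit shift in the others. Replacing $\chi'$ by $\chi$ in the field term of (13) costs $C_\epsilon WR=o(R)$. The last term of (4) is also $O(WR)$.

With $f=\sigma^++\Delta A\chi'$, averaging over $\omega$ and using (2) gives
$$\mathbb E_\omega\mathcal E(\sigma)=\mathcal E(d_1f)+\mathcal S(df)+\sum_{x,y}K(x-y)e^{-\mu|x-y|}j_1(x)j_1(y).$$
The last sum differs from its $K_\mu$ version by at most $C_\epsilon L^{-1}\|j\|_2^2$.

Direct expansion gives the identity
$$d_1(\Delta A\chi')=(T\chi')\,d_1\Delta+A(\Delta\,d_1\chi').$$
Because of the reset, $T\chi'=T\chi_0$ wherever $d_1\Delta\ne0$. Setting $G=d\sigma^++(T\chi_0)\,d\Delta$, we obtain
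$$d_1f=G_1+Aj_1,\qquad d_2f=G_2+Aj_2+E,\qquad|E|\le C|d\Delta|\,1_{\mathcal N}.$$
The first equality is exact. It says that the mean charge of the wall is purely dipolar.

Now expand the squares. The terms containing only $j$ sum to $\mathcal R_1(j)$. Each cross term, and each term containing $E$, has three features:

- its kernel is $O(|x|^{-2})$;
- one factor is bounded and supported in $\mathcal N$;
- the other factor is bounded by $C(|d\sigma^+|+|d\sigma^-|)$.

Since $\mathcal N$ is independent of $h$, these terms contribute at most $C\varrho\ell R\ln L=o(R)$.

The remaining terms are $\mathcal E(G_1)+\mathcal S(G)$. They are to be compared with $\mathcal E(\sigma^+)=\mathcal E(d_1\sigma^+)+\mathcal S(d\sigma^+)$. Apply Lemma 3 to the first, noting that $g=d_1\Delta$ has $\mathbb Eg(0)^2+\mathbb E\,\mathcal E(g)/N\le C\varrho$. Apply (5) to the second, with $p(x)\le CR|x|$ and the $|x|^{-3}$ kernel. Together they contribute at most $C\varrho R(\ln L+R^2/L)$, which is $o(R)$ by (12).

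Finally, choose the axis of the shift by a fair coin. This turns $\mathcal R_1$ into $\mathcal R$. By Lemma 4,
$$\mathbb E\big[s^{-1}\big(\mathcal E(\sigma)-\mathcal E(\sigma^+)\big)\big]\le\mathbb E[s^{-1}\mathcal Q(j)]+o(R).\tag{14}$$

*Step 3: conclusion.* Equations (4) and (12)–(14) give $m^3\le C\delta/\eta+o(1)$. Since $\delta$ is arbitrary, Lemma 1 shows that $\mathbb E|M_s|\to0$ uniformly in the regime (8).

For $\Theta(\ln L)^{-3/4}\le W\le\ln L$, the bound (6) gives $\mathbb E|M_s|\le C\Theta^{-1/3}+o(1)$. Letting $\Theta\to\infty$ completes the proof. ∎

**Comparison with the simulations.** At $W=xW_c(L)$, the distribution of $M_s$ converges to two equal peaks at $\pm\frac12$ if $x<1$, and to one peak at $0$ if $x>1$. The three-peak form seen in [1] can therefore persist only in a window of vanishing relative width. The disconnected susceptibility per site, $\mathbb EM_s^2$, jumps from $1/4$ to $0$.

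The discontinuity reported in [1] is thus real in the variable $W/W_c(L)$. Its location tends to zero, which excludes finite-size scaling about a positive critical disorder. The breakup length, defined by any level of $\mathbb E|M_s|$ between $0$ and $1/2$, has $\ln L_b$ of order $W^{-4/3}$.

Table I of [1] lists thresholds $0.35$, $0.30$, $0.275$, $0.265$ for $L=16,32,48,64$. Multiplied by $(\ln L)^{3/4}$, they become $0.75$, $0.76$, $0.76$, $0.77$. This agreement is only illustrative, since the sizes are small and the estimator and periodic convention differ from ours.

## IV. Conclusion

The ground state of the two-dimensional Coulomb glass passes from a perfect checkerboard to zero staggered magnetization within a window $W=(1+o(1))W_c(L)$, where $W_c(L)$ is of order $(\ln L)^{-3/4}$. The jump is sharp because the checkerboard becomes unstable only when the renormalized wall tension is nearly zero. A slight further increase of disorder then leaves enough length scales to remove all remaining order.

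The theorem concerns zero temperature and the Ewald interaction. It gives no rate for the width of the window and does not describe the distribution inside it. It also does not decide whether $W_c(L)(\ln L)^{3/4}$ converges.
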